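\documentclass[11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\bar{\mathbb{H}}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}

\title{Universality of fixation for $\mathcal{U}$-Ising and $\mathcal{U}$-voter dynamics in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

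\begin{document}

\begin{abstract}
Fontes, Schonmann and Sidoravicius proved that the zero-temperature stochastic Ising model on $\Z^d$, $d\ge 2$, fixates at $+$ when the initial density of $+$ is close to 1. Morris asked whether this extends to the $\U$-Ising and $\U$-voter dynamics, in which a site follows prescribed finite sets of nearby sites. Without frozen vertices, the only general result so far is two-dimensional and assumes that droplets of $-$ disappear in polynomial time. We treat every dimension $d\ge 3$, where the universality classes of bootstrap percolation are indexed by the resistance $r\in\{1,\dots,d+1\}$. We prove that both dynamics fixate at high density for every critical update family of resistance at least 3, with no further assumption. This covers the whole universality class of the Ising model. For subcritical families, we show that they fixate at high density if and only if some direction is unstable. The value 3 is optimal: for each $d\ge 3$ we construct a critical family of resistance 2 whose $\U$-Ising dynamics fails to fixate for every initial density less than 1.
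\end{abstract}

\maketitle

\section{Introduction}

In the \emph{zero-temperature stochastic Ising model}, each site of $\Z^d$ carries a state $+$ or $-$, and at rate 1 it joins the majority of its $2d$ neighbors, tossing a fair coin in case of a tie. A site \emph{fixates at $+$} if it is at $+$ at all large times. Suppose the sites start independently at $+$ with probability $p$. A long-standing conjecture states that for $d\ge 2$, all sites fixate at $+$ as soon as $p>1/2$. Fontes, Schonmann and Sidoravicius \cite{FSS} proved fixation for $p$ close to 1, and Morris \cite{Morris11} showed that the threshold tends to $1/2$ as $d$ tends to infinity.

Both proofs control the $-$ by comparison with \emph{bootstrap percolation}, for which there is now a general theory. An \emph{update family} on $\Z^d$ is a finite nonempty collection $\U$ of finite nonempty subsets of $\Z^d\setminus\{0\}$, called \emph{update rules}. In $\U$-bootstrap percolation, a site $x$ becomes infected forever once $x+X$ is infected for some $X\in\U$. Two-dimensional update families were classified in \cite{BSU,BBPS,BDMS}. In dimension $d$, Balister, Bollob\'as, Morris and Smith \cite{BBMS1,BBMS2,BBMS3} (see also \cite{HS}) showed that there are $d+1$ universality classes, indexed by a geometric quantity called the \emph{resistance}. The families of resistance 1 are \emph{supercritical}, those of resistance $d+1$ are \emph{subcritical}, and the others are \emph{critical}. The family associated with the Ising model has resistance $d$.

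Morris \cite{Morris17} proposed to build a similar theory for spin dynamics, and introduced the following models.

\begin{definition}
Let $\U$ be an update family on $\Z^d$. A rule $X\in\U$ \emph{disagrees with} a site $x$ if all the sites of $x+X$ have the state opposite to that of $x$.
\begin{itemize}
\item In the \emph{$\U$-Ising dynamics}, a site changes state at rate 1 if some rule disagrees with it, and at rate 0 otherwise.
\item In the \emph{$\U$-voter dynamics}, a site changes state at a rate equal to the proportion of the rules that disagree with it.
\end{itemize}
We write $\PP_p$ for the law of either dynamics when the sites start independently at $+$ with probability $p$. We write $p_c$ for the infimum of the $p$ such that $\PP_p$-almost surely all sites fixate at $+$.
\end{definition}

The basic question is to know for which families $p_c<1$. Morris conjectured that this holds for the $\U$-Ising dynamics of all two-dimensional critical families. Blanquicett \cite{Blanquicett} proved $p_c<1$ for two-dimensional critical families under the assumption that a droplet of $-$ surrounded by $+$ disappears in a time polynomial in its diameter, and he checked this assumption for a class of $\U$-voter dynamics. An estimate of this kind is also the key input of \cite{FSS}. It has a counterpart at positive temperature in the recent work of Gheissari and Sly \cite{GS}, which starts from a quasi-polynomial bound on a mixing time.

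Mar\^ech\'e \cite{Mareche}, following Damron, Eckner, Kogan, Newman and Sidoravicius \cite{DEKNS}, obtained fixation for large classes of families in dimensions 1 and 2 by freezing a positive fraction of the sites at $+$. She also showed that her method breaks down in dimension 3, even for families with the same stable directions as the Ising model, and suggested that higher dimensions may be much more complex. To our knowledge, no general fixation theorem was available for $d\ge 3$, with or without frozen vertices.

In this paper we determine, for every $d\ge 3$, the critical classes in which the theorem of Fontes, Schonmann and Sidoravicius holds for all $\U$-Ising dynamics. We prove that $p_c<1$ for both dynamics and every critical family of resistance at least 3 (Theorem \ref{thm_fixation}). No frozen vertices are needed, and nothing is assumed about the lifetime of droplets. The same theorem gives a necessary and sufficient condition for subcritical families. We then show that the conclusion is false in resistance 2 (Theorem \ref{thm_counterexample}). The same construction shows that each critical class contains $\U$-Ising dynamics whose droplets live for a stretched exponential time. Hence Theorem \ref{thm_fixation} cannot be obtained by checking the assumption of \cite{Blanquicett}.

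Some questions are not settled here. We do not prove $p_c=1/2$ for any family. Two-dimensional critical families have resistance 2, and Morris's conjecture about them is neither covered by Theorem \ref{thm_fixation} nor contradicted by Theorem \ref{thm_counterexample}. Finally, we do not decide whether $p_c<1$ for all $\U$-voter dynamics of resistance 2.

The paper is organized as follows. Section \ref{sec_results} contains the statements and an outline of the arguments. In Section \ref{sec_confine} we prove that small sparse droplets cannot make a large droplet grow. In Section \ref{sec_bad} we define the regions where this property is unavailable and show that they are rare. Theorem \ref{thm_fixation} is proved in Section \ref{sec_fixation}, and Theorem \ref{thm_counterexample} in Section \ref{sec_counterexample}.

\section{Notation and results}\label{sec_results}

Throughout the paper, $d\ge 2$. We recall the definition of the resistance in Subsection \ref{sub_resistance} and state our theorems in Subsection \ref{sub_results}. Subsection \ref{sub_outline} outlines the proofs, and Subsection \ref{sub_notation} collects notation.

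\subsection{Resistance}\label{sub_resistance}

A direction $u$ in the unit sphere $\Sph$ is \emph{stable} if no update rule is contained in $\{y:\langle y,u\rangle<0\}$, and \emph{unstable} otherwise. The resistance is defined in \cite{BBMS1} by recursion on the dimension. Let $S\subset\Sph$ be a sphere of any dimension and radius. For $u\in S$, write $S_\eta(u)=\{v\in S:\|v-u\|=\eta\}$. One sets
\[
r(S)=1+\min_H\max_{u\in H}\rho(S,u),
\]
where $H$ ranges over the open hemispheres of $S$. If $u$ is unstable, then $\rho(S,u)=0$. If $u$ is stable, then $\rho(S,u)=1$ when $S$ has dimension 0, and $\rho(S,u)=r(S_\eta(u))$ otherwise; the last value does not depend on $\eta$ once $\eta$ is small. The \emph{resistance} of $\U$ is $r(\Sph)$. For $2\le r\le d$, the $r$-neighbor family, whose rules are the sets of $r$ neighbors of the origin, has resistance $r$.

We only need the first two levels of this recursion.

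\begin{definition}
A stable direction $u\in\Sph$ is \emph{firm} if, for all small enough $\eta>0$, each open hemisphere of the sphere $\{v\in\Sph:\|v-u\|=\eta\}$ contains a stable direction.
\end{definition}

Thus the resistance is at least 3 if and only if each open hemisphere of $\Sph$ contains a firm direction. If all directions are stable, the resistance is $d+1$. In particular, every critical family has an unstable direction.

\subsection{Results}\label{sub_results}

Our main result is the following. Connectedness refers to the nearest-neighbor graph on $\Z^d$.

\begin{theorem}\label{thm_fixation}
Let $\U$ be an update family on $\Z^d$ with resistance at least 3, and consider the $\U$-Ising or the $\U$-voter dynamics.
\begin{enumerate}
\item[(i)] Assume some direction is unstable, which is always the case if $\U$ is critical. Then there exist $p_0=p_0(\U)<1$ and $c=c(d)>0$ such that the following holds for all $p\ge p_0$. Almost surely all sites fixate at $+$, and the set of sites that are ever at $-$ has only finite connected components. Moreover, for all large $t$,
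\[
\PP_p(\text{the origin is at $-$ at some time }s\ge t)\le \exp\big(-(\log t)^{c}\big).
\]
\item[(ii)] Assume all directions are stable. Then for every $p<1$, almost surely some sites remain at $-$ forever.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) remains true, with the same $p_0$ and the same proof, if an arbitrary set of sites is frozen at $+$. It applies in particular to the three-dimensional family that obstructs the argument of \cite{Mareche}, obtained by adding the rule $\{(1,-1,0),(-1,1,0)\}$ to the 3-neighbor family. The proof uses neither the monotonicity of the dynamics nor the symmetry between $+$ and $-$.
\end{remark}

To show that Theorem \ref{thm_fixation} is optimal, we use long-range versions of the $r$-neighbor families. A \emph{coordinate subspace} is the linear span of some of the basis vectors $e_1,\dots,e_d$. For $2\le r\le d$ and an integer $b\ge 1$, let $\U_{r,b}$ be the family of all subsets of $\{-2b,\dots,2b\}^d\setminus\{0\}$ that meet every coordinate subspace of dimension $d-r+1$.

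If $u$ has at most $r-1$ nonzero coordinates, it is orthogonal to one of these subspaces, so it is stable. If $u$ has at least $r$ nonzero coordinates, then $\{-\operatorname{sgn}(u_j)e_j:u_j\neq0\}$ is a rule, so $u$ is unstable. Hence $\U_{r,b}$ has the same stable directions as the $r$-neighbor family. It is therefore critical, with resistance $r$.

\begin{theorem}\label{thm_counterexample}
Let $2\le r\le d$, and let $b$ be large enough depending on $d$. For every $p<1$, the $\U_{r,b}$-Ising dynamics has the following properties.
\begin{enumerate}
\item[(i)] There exists $C=C(d)$ such that for all large $t$,
\[
\PP_p(\text{the origin is at $-$ at some time }s\ge t)\ge \exp\big(-(\log t)^{C}\big).
\]
\item[(ii)] If $r=2$ and $d\ge 3$, almost surely some sites do not fixate at $+$.
\end{enumerate}
\end{theorem}

By part (i), the tail bound in Theorem \ref{thm_fixation} cannot be improved, apart from the value of $c$. For resistance 1, the family $\{\{e_1\}\}$ gives a linear voter model, in which the origin is at $-$ with probability $1-p$ at all times. We thus obtain the following classification.

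\begin{corollary}
Let $d\ge 3$ and $1\le r\le d$. The $\U$-Ising dynamics satisfies $p_c<1$ for every update family $\U$ on $\Z^d$ of resistance $r$ if and only if $r\ge 3$.
\end{corollary}

\subsection{Outline of the proofs}\label{sub_outline}

A droplet is a polytope whose outer normals are stable. The $-$ in an isolated droplet cannot leave it, and if some direction is unstable, a suitable sequence of clock rings erases them. Such sequences also drive the arguments of \cite{Mareche}. They show that a droplet of diameter $L$ disappears within a time $\exp(L^C)$, and this is the only information on lifetimes that we use.

The multiscale argument of \cite{FSS,Blanquicett} waits for the droplets of one scale to disappear. In the meantime, it lets the larger and rarer droplets of the next scale spread at maximal speed. With a waiting time as long as $\exp(L^C)$, these would cover the whole space.

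We therefore handle three consecutive scales $L_k$, $L_{k+1}$, $L_{k+2}$ at once, each a stretched exponential of the previous one. The time needed to erase the droplets of the first scale is much larger than $L_{k+1}$, but much smaller than $L_{k+2}$. The droplets of the third scale can thus be left to spread freely. For those of the second scale, we show that they stay confined during the whole waiting time. Indeed, a small droplet touching a face with a firm normal only produces a small bump on this face, and the small droplets are too sparse for the bumps to link up. This is the step that needs resistance 3. In resistance 2, one small droplet may add a whole layer to a face.

The tools used for this confinement come from bootstrap percolation. We merge droplets as in \cite{AL,BSU}, and our bumps are simple versions of the icebergs of \cite{BDMS,BBMS1}. The principle that a face sees a lower-dimensional process goes back to \cite{Schonmann,CC}.

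For Theorem \ref{thm_counterexample}, we use the fact that a long-range threshold interaction sustains a mixture of $+$ and $-$, as observed for threshold voter models in \cite{CD}. On the scale of boxes of side $b$, the $-$ dominate an $r$-neighbor bootstrap percolation with rare deaths, a relative of the model with sexual reproduction in \cite{Durrett}. We renormalize this process, in the spirit of the sparse error hierarchies of \cite{Gacs}. When $r=2$ and $d\ge3$, we find that a cube of side $L$ lives for a time $\exp(L^\alpha)$ and can be created with probability $\exp(-L^\beta)$, where $\beta<\alpha$. The cubes still alive at time $t$ then have density $t^{-o(1)}$, which is enough to feed the growth of a large droplet forever.

\subsection{Notation}\label{sub_notation}

Distances are Euclidean, and $B(x,s)$ is the closed ball of $\R^d$ with center $x$ and radius $s$. The \emph{$s$-neighborhood} of a set consists of the points at distance at most $s$ from it. We write $\HH_u(a)=\{x\in\R^d:\langle x,u\rangle\le a\}$, and $R=\max\{\|y\|:y\in X,\,X\in\U\}$.

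We use the following graphical construction (see \cite{Swart} for the general theory). Each site has a \emph{$+$ clock} and a \emph{$-$ clock}, which are Poisson processes of rate 1. Each ring is labeled with a uniformly chosen rule. The clocks, the labels and the initial states are all independent. Suppose the $+$ clock of $x$ rings with label $X$. In the $\U$-voter dynamics, $x$ is set to $+$ if $x+X$ is entirely at $+$. In the $\U$-Ising dynamics, $x$ is set to $+$ if $x+X'$ is entirely at $+$ for some $X'\in\U$. The $-$ clocks act symmetrically. This gives the required rates, and both dynamics have the following two properties.
\begin{itemize}
\item[(F1)] A site $x$ can switch to $-$ only when its $-$ clock rings, and only if $x+X$ is entirely at $-$ for some $X\in\U$.
\item[(F2)] If the $+$ clock of $x$ rings with label $X$ while $x+X$ is entirely at $+$, then $x$ is at $+$ after the ring.
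\end{itemize}
The proof of Theorem \ref{thm_fixation}(i) uses nothing else about the dynamics.

\section{Firm directions: confining the droplets}\label{sec_confine}

In Sections \ref{sec_confine} to \ref{sec_fixation}, $\U$ has resistance at least 3. The present section is deterministic. Its goal is Proposition \ref{prop_two_scales}, which encloses a sparse family of small sets and a sparse family of large sets in a region that the $-$ cannot leave.

\begin{lemma}\label{lem_directions}
There exist a finite set $\T$ of stable directions, finite sets $\T_u$ of stable directions for $u\in\T$, and a constant $M\ge1$ with the following properties.
\begin{enumerate}
\item[(i)] If $u\in\T$ and $v\in\T_u$, then $\langle u,v\rangle>0$, and every $y\in\bigcup_{X\in\U}X$ with $\langle y,u\rangle<0$ satisfies $\langle y,v\rangle<0$.
\item[(ii)] For all $z\in\R^d$, $\lambda\ge0$ and $u\in\T$, the following sets are contained in $B(z,M\lambda)$:
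\begin{align*}
D(z,\lambda)&=\{x:\langle x-z,u'\rangle\le\lambda\text{ for all }u'\in\T\},\\
\Pi_u(z,\lambda)&=\{x:\langle x-z,u\rangle\ge0\text{ and }\langle x-z,v\rangle\le\lambda\text{ for all }v\in\T_u\}.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
For every $w\in\Sph$ there is a firm direction $u$ with $\langle u,w\rangle>0$. By compactness, a finite set $\T$ of firm directions suffices for all $w$. Then $D(0,1)$ contains no half-line, so it is bounded.

Fix $u\in\T$. Choose $\eta$ small enough for the definition of firmness to apply, and for (i) to hold whenever $\|v-u\|=\eta$. For every unit vector $w$ orthogonal to $u$, there is a stable $v$ with $\|v-u\|=\eta$ and $\langle v,w\rangle>0$. Again a finite set $\T_u$ of such directions suffices. Any nonzero vector $hu+w$ with $h\ge0$ and $w$ orthogonal to $u$ then has a positive scalar product with some $v\in\T_u$. Hence $\Pi_u(0,1)$ is bounded. Property (ii) follows by scaling and translation.
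\end{proof}

We call $D(z,\lambda)$ a \emph{droplet} and $\Pi_u(z,\lambda)$ a \emph{tent}, with \emph{center} $z$ and \emph{size} $\lambda$. Note that $D(z,\lambda+s)$ contains the $s$-neighborhood of $D(z,\lambda)$.

A set $W\subset\R^d$ is \emph{sealed} if there are no $x\in\Z^d\setminus W$ and $X\in\U$ with $x+X\subset W$. An intersection of sealed sets is sealed. A union of sealed sets at mutual distances greater than $2R$ is sealed, because each $x+X$ has diameter at most $2R$. If $u$ is stable, then $\HH_u(a)$ is sealed, so droplets are sealed. The next lemma says that a tent standing on a half-space is sealed too.

\begin{lemma}\label{lem_tent}
Let $u\in\T$ and $\langle z,u\rangle=a$. Then $\HH_u(a)\cup\Pi_u(z,\lambda)$ is sealed.
\end{lemma}

\begin{proof}
This set is the intersection, over $v\in\T_u$, of the sets $\HH_u(a)\cup\HH_v(\langle z,v\rangle+\lambda)$. Suppose $x$ lies outside one of these sets while $x+X$ lies inside it. Then each $y\in X$ satisfies $\langle y,u\rangle<0$ or $\langle y,v\rangle<0$. By Lemma \ref{lem_directions}(i), the second inequality holds in both cases. This contradicts the stability of $v$.
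\end{proof}

We say that a finite set $A\subset\R^d$ is \emph{$L$-sparse} if every ball of radius $L^9$ contains at most $L$ points of $A$. In the rest of this section, $L$ is large enough depending on $M$ and $R$.

\begin{lemma}\label{lem_cover}
Let $A$ be $L$-sparse and let $0<s\le L^4$. There exist droplets $D(z_i,\lambda_i)$ with $\lambda_i\le2Ls$, each containing a point of $A$, whose union contains the $s$-neighborhood of $A$, and such that the droplets $D(z_i,\lambda_i+s)$ are pairwise disjoint.
\end{lemma}

\begin{proof}
We maintain a partition of $A$, in which each part $I$ has a center $z_I$ satisfying
\begin{equation}\label{eq_part}
\langle x-z_I,u\rangle+2s\le 2s|I|\qquad\text{for all }x\in I\text{ and }u\in\T.
\end{equation}
Initially the parts are the singletons, each centered at its point. If $D(z_I,2s|I|)$ and $D(z_J,2s|J|)$ have a common point $w$ for two distinct parts $I$ and $J$, we replace these parts by $I\cup J$, with center $z_I+z_J-w$. This preserves \eqref{eq_part}, since $\langle w-z_J,u\rangle\le2s|J|$ and $\langle w-z_I,u\rangle\le2s|I|$. We repeat this operation as long as possible.

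No part ever has more than $L$ points. Indeed, the first such part would have at most $2L$ points, so it would lie in a ball of radius $4MLs\le L^9$, against the sparsity of $A$. When the procedure stops, the droplets $D(z_I,2s|I|-s)$ have the required properties by \eqref{eq_part}.
\end{proof}

The next lemma is the only place where firmness is used.

\begin{lemma}\label{lem_face}
Let $A$ be $L$-sparse. Let $\mathcal D$ be a family of disjoint droplets of diameter at most $L^6$, each containing a point of $A$. For every $u\in\T$ and $a\in\R$, there exists a sealed set $W$ such that
\[
\HH_u(a)\subset W\subset\HH_u(a+L^8),
\]
and each $D\in\mathcal D$ is either contained in $W$ or at distance greater than $2R$ from $W$.
\end{lemma}

\begin{proof}
The idea is to cover with tents the droplets that come close to the half-space, then those that come close to the tents, and so on. Sparsity will force this procedure to stop before the tents become tall.

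We maintain a finite family of tents $\Pi_u(z,\lambda)$ with centers on the hyperplane $H=\{x:\langle x,u\rangle=a\}$. We let $W$ be the union of these tents and $\HH_u(a)$. Initially there are no tents. We perform the following two operations as long as one of them is possible.

\emph{Absorption.} Suppose $D\in\mathcal D$ is within distance $2R$ of $W$ but is not contained in $W$. Then $D$ has a point strictly above $H$. If $D$ is not within distance $2R$ of any tent, it is within distance $2R$ of $\HH_u(a)$, hence by convexity of some $z\in H$, and we add the tent $\Pi_u(z,0)=\{z\}$. Now take a tent within distance $2R$ of $D$ and increase its size by $L^6+2R$. The enlarged tent contains the part of $D$ that lies above $H$, so $D$ is contained in the new set $W$. We say that this tent has \emph{absorbed} $D$.

\emph{Merging.} Suppose two of the tents, $\Pi_u(z,\lambda)$ and $\Pi_u(z',\lambda')$, are within distance $2R$. Since $\langle u,v\rangle>0$ for $v\in\T_u$, each tent contains its orthogonal projection on $H$. Hence $\Pi_u(z,\lambda+2R)$ and $\Pi_u(z',\lambda')$ have a common point $w\in H$. We replace the two tents by $\Pi_u(z+z'-w,\lambda+\lambda'+2R)$. Its center is on $H$, and it contains both of them by the computation in the proof of Lemma \ref{lem_cover}. It inherits the droplets they have absorbed.

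The set $W$ only increases, so each droplet is absorbed at most once. Each merging reduces the number of tents. Hence the procedure stops.

A tent that has absorbed $j$ droplets meets each of them, and its size is at most $j(L^6+4R)\le2jL^6$. We claim that $j\le L$ throughout. Otherwise, the first tent with $j>L$ has $j\le2L$. The droplets it has absorbed then provide more than $L$ points of $A$ within distance $4ML^7+L^6\le L^9$ of its center, which is impossible. Therefore all tents have size at most $2L^7$, and $W\subset\HH_u(a+2ML^7)\subset\HH_u(a+L^8)$.

When the procedure stops, the statement about $\mathcal D$ holds because no absorption is possible. Since no merging is possible, each set $x+X$ meets at most one tent. Hence $W$ is sealed, by Lemma \ref{lem_tent} and the stability of $u$.
\end{proof}

\begin{proposition}\label{prop_two_scales}
Let $L'\ge L^{10}$, let $A$ be $L$-sparse and let $A'$ be $L'$-sparse. There exists a sealed set $W=W'\cup P_1\cup\dots\cup P_n$ such that:
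\begin{enumerate}
\item[(i)] $W$ contains the $L^4$-neighborhood of $A$ and the $(L')^2$-neighborhood of $A'$;
\item[(ii)] $W'$ is contained in the $(L')^4$-neighborhood of $A'$;
\item[(iii)] each $P_i$ contains a point of $A$, has diameter at most $L^6$, and is at distance greater than $2R$ from $W\setminus P_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem_cover} to $A$ with $s=L^4$. This gives a family $\mathcal D$ of droplets of diameter at most $4ML^5\le L^6$, at mutual distances greater than $2R$. Apply it also to $A'$, with $L'$ in place of $L$ and $s=(L')^2$. This gives droplets $D(z_j,\lambda_j)$ with $\lambda_j\le2(L')^3$.

For each $j$ and $u\in\T$, let $W_{j,u}$ be the set given by Lemma \ref{lem_face} for $\mathcal D$ and $a=\langle z_j,u\rangle+\lambda_j$. The set $W_j=\bigcap_{u\in\T}W_{j,u}$ is sealed, and
\[
D(z_j,\lambda_j)\subset W_j\subset D(z_j,\lambda_j+L^8).
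\]
Thus $W_j$ contains a point of $A'$ and has diameter at most $(L')^4$. Since $L^8+2R<(L')^2$, the $W_j$ are at mutual distances greater than $2R$.

If $D\in\mathcal D$ is not contained in $W_j$, then it is not contained in some $W_{j,u}$, so it is at distance greater than $2R$ from $W_j$. We let $W'=\bigcup_jW_j$, and we let the $P_i$ be the droplets of $\mathcal D$ that are contained in no $W_j$. Then $W$ is a union of sealed sets at mutual distances greater than $2R$, and (i)--(iii) hold.
\end{proof}

\section{Exceptional regions: bad cells}\label{sec_bad}

From now until the proof of Theorem \ref{thm_fixation}(ii), we assume there is an unstable direction $u_0$, and we fix a rule $X_0\subset\{y:\langle y,u_0\rangle<0\}$. In this section we define, at each scale, the cells where our argument may fail, and we show that they are rare (Proposition \ref{prop_bad}).

Let $\ell$ be a large constant depending only on $\U$. All the estimates below hold once $\ell$ is large enough. A sequence of integers $(L_k)_{k\ge0}$ is \emph{admissible} if
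\[
\ell\le L_0\le e^{\sqrt\ell}\qquad\text{and}\qquad \exp(L_k^{1/3})\le L_{k+1}\le\exp(L_k^{1/2})\quad\text{for all }k\ge0.
\]
Every integer $L\ge\ell$ belongs to an admissible sequence. To see this, iterate $L\mapsto\lfloor\exp(L^{1/2})\rfloor$ to obtain the later terms, and iterate $L\mapsto\lceil(\log L)^2\rceil$, as long as $L>e^{\sqrt\ell}$, to obtain the earlier ones.

We fix an admissible sequence, and set
\[
t_0=0,\qquad t_{k+1}=\lceil\exp(L_k^{23d})\rceil,\qquad p_0=1-e^{-31d\sqrt\ell}.
\]
We have $L_{k+1}\ge L_k^{11}$ and $t_{k+1}\ge2t_k$. Since $L_{k+1}\ge\exp(\exp(L_{k-1}^{1/3}/3))$ for $k\ge1$, we also have
\begin{equation}\label{eq_times}
t_k\le\sqrt{L_{k+1}}\qquad\text{for all }k\ge0.
\end{equation}

We need two kinds of events concerning the clocks. The first one erases a droplet. Let $V\subset\R^d$ be bounded, and list its sites as $x_1,\dots,x_m$, with $\langle x_j,u_0\rangle$ nondecreasing and ties broken lexicographically. We say $V$ is \emph{swept} during $(n,n+1]$ if both of the following hold:
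\begin{itemize}
\item no $-$ clock of a site of $V$ rings during $(n,n+1]$;
\item for each $j$, the $+$ clock of $x_j$ rings with label $X_0$ during $(n+\frac{j-1}m,n+\frac jm]$.
\end{itemize}
When $m$ is large, this event has probability at least $e^{-m}(2|\U|m)^{-m}\ge e^{-m^2}$.

The second kind of event allows the $-$ to travel. A \emph{chain of $n$ rings} is a sequence $(x_1,s_1),\dots,(x_n,s_n)$ such that $s_1<\dots<s_n$, the $-$ clock of $x_i$ rings at time $s_i$, and $\|x_{i+1}-x_i\|\le R$ for all $i<n$. We say it \emph{ends at} $x_n$.

A \emph{$k$-cell} is a set $z+\{0,\dots,L_k-1\}^d$ with $z\in L_k\Z^d$, and $z$ is its \emph{base point}.

\begin{definition}\label{def_bad}
We define bad cells by recursion, and denote by $B_k$ the set of base points of the bad $k$-cells. A $0$-cell is \emph{bad} if it contains a site that is initially at $-$. A $(k+1)$-cell is \emph{bad} if it contains a site $x$ for which at least one of the following holds:
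\begin{enumerate}
\item[(a)] $B(x,L_k^{10})$ contains more than $L_k$ points of $B_k$;
\item[(b)] $B(x,L_k^{10})$ is swept during none of the intervals $(n,n+1]$ with $n$ an integer and $t_k\le n<t_{k+1}$;
\item[(c)] some chain of $\lfloor L_{k+1}/R\rfloor$ rings, all during $(0,t_k]$, ends at $x$.
\end{enumerate}
A cell that is not bad is \emph{good}.
\end{definition}

\begin{proposition}\label{prop_bad}
Let $p\ge p_0$, and let $q_k$ be the probability that a given $k$-cell is bad. Then $q_k\le L_k^{-30d}$ and $q_{k+1}\le e^{-L_k}$ for all $k\ge0$.
\end{proposition}

\begin{proof}
By induction on $k$, whether a $k$-cell is bad depends only on the initial states, clocks and labels of the sites within distance $L_k$ of the cell. Hence the $k$-cells whose base points lie in a given class modulo $4L_k\Z^d$ are bad independently of each other.

We have $q_0\le(1-p)L_0^d\le L_0^{-30d}$. Assume $q_k\le L_k^{-30d}$, write $L=L_k$, and fix a site $x$. We show that each of (a), (b) and (c) has probability at most $e^{-2L}$.

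The ball $B(x,L^{10})$ contains at most $L^{10d}$ base points of $k$-cells. If (a) holds, at least $h=\lceil L/4^d\rceil$ of those in $B_k$ lie in the same class. So (a) has probability at most $(L^{10d}q_k)^h\le L^{-20dh}\le e^{-2L}$.

The same ball contains at most $L^{11d}$ sites. It is swept during each unit interval with probability at least $\exp(-L^{22d})$, independently for different intervals. So (b) has probability at most $\exp(-\frac12t_{k+1}\exp(-L^{22d}))\le e^{-2L}$.

Finally, let $n=\lfloor L_{k+1}/R\rfloor$. The expected number of chains in (c) is at most
\[
\frac{((2R+1)^dt_k)^n}{n!}\le\Big(\frac{e(2R+1)^dt_k}{n}\Big)^n\le e^{-n}\le e^{-2L},
\]
where we used \eqref{eq_times}.

A union bound over the sites of the cell gives $q_{k+1}\le3L_{k+1}^de^{-2L}\le e^{-L}$. Since $\log L_{k+1}\le\sqrt L$, this is at most $L_{k+1}^{-30d}$.
\end{proof}

\section{Fixation at $+$: proof of Theorem \ref{thm_fixation}}\label{sec_fixation}

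We first show that the $-$ stay close to bad cells, whose scale increases with time. Let $Z_k$ be the set of sites within distance $L_k^6$ of $B_k$.

\begin{proposition}\label{prop_induction}
Almost surely, the following statements hold for all $k\ge0$.
\begin{enumerate}
\item[(i)] Every site that is at $-$ at time $t_k$ is within distance $L_k^4$ of $B_k$ or within distance $L_{k+1}^2$ of $B_{k+1}$.
\item[(ii)] Every site that is at $-$ at some time in $[t_k,t_{k+1}]$ belongs to $Z_k\cup Z_{k+1}\cup Z_{k+2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Statement (i) holds for $k=0$ by the definition of $B_0$. We assume (i) for $k$, and prove (ii) for $k$ and (i) for $k+1$. The idea is that, far from $B_{k+2}$, Proposition \ref{prop_two_scales} confines the $-$ until time $t_{k+1}$, and the small isolated pieces $P_i$ are swept before that time.

Both conclusions are trivial for a site within distance $L_{k+2}^2$ of $B_{k+2}$. We thus fix a site $x$ at distance greater than $L_{k+2}^2$ from $B_{k+2}$. Then all the sites of $B(x,3L_{k+2})$ lie in good $(k+2)$-cells.

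Let $A'=B_{k+1}\cap B(x,3L_{k+2})$. Let $A$ be the set of points of $B_k\cap B(x,3L_{k+2})$ that lie in good $(k+1)$-cells. A ball of radius $L_k^9$ that contains a point $y\in A$ is contained in $B(y,L_k^{10})$, and condition (a) of Definition \ref{def_bad} fails at $y$. Hence $A$ is $L_k$-sparse. For the same reason, $A'$ is $L_{k+1}$-sparse. Let $W=W'\cup P_1\cup\dots\cup P_n$ be given by Proposition \ref{prop_two_scales}, with $L=L_k$ and $L'=L_{k+1}$.

\begin{claim}\label{claim_confined}
The sites of $B(x,L_{k+2})\setminus W$ are at $+$ throughout $[t_k,t_{k+1}]$.
\end{claim}

\begin{proof}
We first check that every site of $B(x,2L_{k+2})$ that is at $-$ at time $t_k$ belongs to $W$. By (i), such a site is within distance $L_{k+1}^2$ of $A'$, or within distance $L_k^4$ of some $y\in B_k\cap B(x,3L_{k+2})$. In the second case, if $y\notin A$, then $y$ lies in a bad $(k+1)$-cell, so the site is again within distance $L_{k+1}^2$ of $A'$. In all cases it belongs to $W$, by Proposition \ref{prop_two_scales}(i).

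Now suppose that a site $y\in B(x,L_{k+2})\setminus W$ is at $-$ at some time $s\in[t_k,t_{k+1}]$. Either $y$ was at $-$ at time $t_k$, or it switched to $-$ at a ring of its $-$ clock during $(t_k,s]$. In the second case, since $W$ is sealed, (F1) gives a site $y'\notin W$ with $\|y'-y\|\le R$ that was at $-$ just before this ring. We repeat the argument with $y'$, and so on, until we reach a site that was at $-$ at time $t_k$.

The rings met in this way form a chain ending at $y$. As $y$ lies in a good $(k+2)$-cell, condition (c) shows that there are fewer than $\lfloor L_{k+2}/R\rfloor$ of them. The procedure therefore stops at a site of $B(x,2L_{k+2})\setminus W$ that is at $-$ at time $t_k$. This contradicts the first paragraph.
\end{proof}

By Claim \ref{claim_confined}, if $x$ is at $-$ at some time in $[t_k,t_{k+1}]$, then $x\in W$. So $x$ is within distance $L_{k+1}^4$ of $B_{k+1}$ or within distance $L_k^6$ of $B_k$. This proves (ii).

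To prove (i) for $k+1$, assume in addition that $x$ is at distance greater than $L_{k+1}^4$ from $B_{k+1}$. We must show that $x$ is at $+$ at time $t_{k+1}$. We have $x\notin W'$, so by Claim \ref{claim_confined} we may assume that $x\in P_i$ for some $i$. The sites outside $P_i$ that are within distance $R$ of $P_i$ belong to $B(x,L_{k+2})\setminus W$. Hence they are at $+$ throughout $[t_k,t_{k+1}]$.

The $(k+1)$-cell containing $x$ is good, so $B(x,L_k^{10})$ is swept during some unit interval contained in $[t_k,t_{k+1}]$. This ball contains $P_i$. When the sweep reaches a site $y\in P_i$, each site of $y+X_0$ either lies outside $P_i$, and is then at $+$, or is a site of $P_i$ that comes earlier in the sweep. No $-$ clock rings in $P_i$ during the sweep. By (F2) and induction along the sweep, all the sites of $P_i$ are thus at $+$ at its end. By (F1), none of them can be the first to return to $-$ before time $t_{k+1}$. Hence $x$ is at $+$ at time $t_{k+1}$.
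\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fixation}(i)]
Let $p\ge p_0$. There are at most $L_j^{6d}$ base points of $j$-cells within distance $2L_j^6$ of the origin. By Proposition \ref{prop_bad}, for $j\ge1$,
\begin{equation}\label{eq_near}
\PP_p\big(B_j\cap B(0,2L_j^6)\neq\emptyset\big)\le L_j^{6d}e^{-L_{j-1}}\le e^{-L_{j-1}/2}.
\end{equation}

Given a large $t$, choose an admissible sequence with $L_k=\lfloor(\log t)^{1/(24d)}\rfloor$ for some $k$. This is allowed because $p_0$ does not depend on the sequence. Then $t_{k+1}\le t$. By Proposition \ref{prop_induction}(ii), if the origin is at $-$ at some time $s\ge t$, it belongs to $Z_j$ for some $j\ge k+1$. By \eqref{eq_near}, this has probability at most $2e^{-L_k/2}$. This proves the tail bound with $c=1/(25d)$. Letting $t$ tend to infinity, we see that the origin, and hence every site, almost surely fixates at $+$.

It remains to study the connected components. Fix any admissible sequence. By Proposition \ref{prop_induction}(ii), the sites that are ever at $-$ belong to $Z=\bigcup_{i\ge0}Z_i$.

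\begin{claim}\label{claim_paths}
For every $j\ge0$, a path in $Z$ whose endpoints are at distance at least $L_j^8$ meets $\bigcup_{i>j}Z_i$.
\end{claim}

\begin{proof}
With the convention $L_{-1}=0$, the statement is trivial for $j=-1$. Assume it holds for $j-1$. Suppose that a path in $Z$ starts at $x$, ends at distance at least $L_j^8$ from $x$, and avoids $\bigcup_{i>j}Z_i$.

For $0\le n\le L_j$, let $x_n$ be its first site at distance at least $5nL_j^6$ from $x$. Follow the path from $x_n$ until it is first at distance at least $L_{j-1}^8$ from $x_n$. By the induction hypothesis, this portion meets $Z_j$. So there is a point of $B_j$ within distance $L_j^6+L_{j-1}^8+1\le2L_j^6-1$ of $x_n$.

The $x_n$ are at mutual distances at least $5L_j^6-1$. We have therefore found $L_j+1$ distinct points of $B_j$ in $B(x,L_j^{10})$. By condition (a), the $(j+1)$-cell containing $x$ is bad. Hence $x\in Z_{j+1}$, a contradiction.
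\end{proof}

Suppose the origin belongs to an infinite component of $Z$. For any $j$, follow an infinite self-avoiding path in $Z$ from the origin until it is first at distance at least $L_j^8$. By Claim \ref{claim_paths}, for some $i>j$ there is a point of $B_i$ within distance $L_i^6+L_j^8+1\le2L_i^6$ of the origin. By \eqref{eq_near}, the probability of this event tends to 0 as $j$ tends to infinity. Translation invariance completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fixation}(ii)]
If all directions are stable, the convex hull of each rule $X$ contains the origin. Since $X\subset\Z^d$, there are nonnegative integers $(a_{X,y})_{y\in X}$, not all zero, with $\sum_{y\in X}a_{X,y}\,y=0$. Let $m$ be the largest of all these integers, let $Y=\bigcup_{X\in\U}X$, and set
\[
F=\Big\{\sum_{y\in Y}n_y\,y: n_y\in\{0,\dots,m\}\text{ for all }y\in Y\Big\}.
\]

Let $x=\sum_yn_y\,y\in F$ and $X\in\U$. If $n_y=m$ for all $y\in X$, subtracting $a_{X,y}$ from these coefficients gives another representation of $x$. We may thus assume that $n_y<m$ for some $y\in X$, and then $x+y\in F$. So $x+X$ meets $F$ for every $x\in F$ and $X\in\U$. Consequently, if a translate of $F$ is entirely at $-$, none of its sites can be the first to switch to $+$. Almost surely, some translate of $F$ is initially at $-$.
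\end{proof}

\section{Long-lived droplets: proof of Theorem \ref{thm_counterexample}}\label{sec_counterexample}

In this section, $2\le r\le d$, $p<1$, and we consider the $\U_{r,b}$-Ising dynamics. We first show that boxes rich in $-$ evolve at least as favorably as an $r$-neighbor bootstrap percolation with rare errors, and that this property passes to larger and larger scales. We then deduce the two parts of the theorem.

\subsection{Occupied boxes}

We set
\[
K=2^{d+3}d,\qquad m=\frac{K^{d-r+1}}{2^{d+2}},\qquad N=\big((d+1)m+1\big)(2dK+1).
\]
The integer $m$ is at least 2. If $r=2$ and $d\ge3$, then $m\ge2dK$.

A \emph{$k$-box} is a set $z+\{0,\dots,bK^k-1\}^d$ with $z\in bK^k\Z^d$. We identify the $k$-boxes with the sites of $\Z^d$ in the natural way. Each $(k+1)$-box consists of $K^d$ $k$-boxes, its \emph{sub-boxes}. For an integer $n\ge0$, the \emph{$k$-time $n$} is the time $nN^k$, and the \emph{$k$-step $n$} is the time interval $(nN^k,(n+1)N^k]$. Each $(k+1)$-step consists of $N$ $k$-steps, its \emph{sub-steps}.

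A \emph{slice} of a $0$-box is a nonempty intersection of this box with a translate of a coordinate subspace of dimension $d-r+1$. Each slice has $v=b^{d-r+1}$ sites. A $0$-box is \emph{occupied} if each of its slices has at least $v/6$ sites at $-$. It is \emph{unmarked} in the $0$-step $n$ if each of its slices contains:
\begin{enumerate}
\item[(1)] fewer than $v/6$ sites whose $+$ clock rings during $(n,n+1/8]$;
\item[(2)] at least one site whose $-$ clock rings during $(n,n+1/8]$ and whose $+$ clock does not ring during $(n,n+1]$;
\item[(3)] at least $v/6$ sites whose $-$ clock rings during $(n,n+1]$ and whose $+$ clock does not ring during $(n,n+1]$.
\end{enumerate}
Otherwise it is \emph{marked}.

A $(k+1)$-box is \emph{occupied} if all but at most $m$ of its sub-boxes are occupied, and \emph{full} if all of them are. It is \emph{marked} in a $(k+1)$-step if, among the $K^dN$ pairs formed by a sub-box and a sub-step, more than $m$ are marked.

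For each $k$, the marks depend only on the clocks, and they are independent for different pairs of a $k$-box and a $k$-step. Let $\varepsilon_k$ be the probability of a mark at level $k$. We have $1-e^{-1/8}<1/6<(1-e^{-1})e^{-1}$, and a $0$-box has at most $(2b)^d$ slices. By Hoeffding's inequality, $\varepsilon_0$ thus tends to 0 as $b$ tends to infinity. We take $b$ so large that $\varepsilon_0\le(K^dN)^{-(m+1)}$. By induction, $\varepsilon_{k+1}\le(K^dN\varepsilon_k)^{m+1}\le\varepsilon_k^m$, so
\begin{equation}\label{eq_marks}
\varepsilon_k\le\varepsilon_0^{m^k}\le\exp(-m^k).
\end{equation}

\begin{proposition}\label{prop_renormalization}
Let $k,n\ge0$, and let $Q$ be a $k$-box that is unmarked in the $k$-step $n$.
\begin{enumerate}
\item[(i)] If $Q$ is occupied at $k$-time $n$, then it is occupied at $k$-time $n+1$.
\item[(ii)] Suppose $Q$ has $r$ neighboring $k$-boxes, along $r$ different axes, that are occupied at $k$-time $n$ and unmarked in the $k$-step $n$. Then $Q$ is occupied at $k$-time $n+1$.
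\item[(iii)] If $Q$ is occupied at $k$-time $n$, then each $0$-box in $Q$ is occupied at some time $s\ge nN^k$.
\end{enumerate}
\end{proposition}

\begin{proof}
We proceed by induction on $k$.

\emph{Case $k=0$.} Statement (iii) is trivial. Say that a ring of the $-$ clock of $x$ \emph{succeeds} if $x$ is at $-$ just after it. By the definition of $\U_{r,b}$, this happens if each translate through $x$ of a coordinate subspace of dimension $d-r+1$ contains a site at $-$ within sup-distance $2b$ of $x$.

Suppose $Q$ is occupied at time $n$. By (1), each slice of $Q$ contains a $-$ throughout $[n,n+1/8]$. So all rings of $-$ clocks in $Q$ succeed during this interval. By (2), each slice then contains a $-$ throughout $[n,n+1]$, so all rings of $-$ clocks in $Q$ succeed until time $n+1$. By (3), $Q$ is occupied at time $n+1$. This proves (i).

For (ii), we have just seen that all slices of the $r$ neighbors contain a $-$ throughout $[n,n+1]$. A coordinate subspace of dimension $d-r+1$ contains at least one of the $r$ axes. Its translate through any $x\in Q$ therefore meets one of these neighbors in a slice. Hence all rings of $-$ clocks in $Q$ succeed, and we conclude by (3).

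\emph{From $k$ to $k+1$.} The idea is that a box with few vacancies fills up during any long stretch of time without marks, and that such a stretch must exist. Consider the $(k+1)$-box $Q$, together with its $r$ neighbors in case (ii). These boxes contain at most $(d+1)m$ marks of level $k$ during the step. By the choice of $N$, there is a run of $2dK+1$ consecutive sub-steps in which none of their sub-boxes is marked.

Let $Q'$ be one of these boxes that is occupied at the beginning of the step. By (i) at level $k$, at most $2m$ of its sub-boxes are unoccupied when the run starts. Identify its sub-boxes with $\{0,\dots,K-1\}^d$. Each point of this cube differs in at most $r-1$ coordinates from at most $2^dK^{r-1}$ points, and $2m\cdot2^dK^{r-1}<K^d$. So there is a point $w$ such that all sub-boxes differing from $w$ in at most $r-1$ coordinates are occupied. Any other sub-box has $r$ neighbors, along different axes, that are closer to $w$ in the $\ell^1$ distance. By (i) and (ii) at level $k$, and by induction on this distance, $Q'$ is full after $dK$ sub-steps of the run.

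In case (ii), the $r$ neighbors of $Q$ are thus full after $dK$ sub-steps. Then $Q$ is full after at most $dK$ more. This follows from (i) and (ii) at level $k$, by induction on the sum of the distances from a sub-box to the $r$ faces that $Q$ shares with these neighbors.

In both cases, all sub-boxes of $Q$ are occupied at the beginning of the last sub-step of the run, and they are unmarked in this sub-step. Statement (iii) follows from (iii) at level $k$. Finally, a sub-box that is not marked later in the step remains occupied until its end. This gives (i) and (ii).
\end{proof}

\subsection{Slow fixation}

\begin{proof}[Proof of Theorem \ref{thm_counterexample}(i)]
Given a large $t$, let $k$ be the smallest integer with $m^k\ge\log(4t)$. A $k$-box $Q$ has $|Q|=(bK^k)^d\le(\log t)^{C'}$ sites, where $C'$ depends only on $d$. With probability $(1-p)^{|Q|}$, all of them are initially at $-$, and then $Q$ is occupied at time 0. By \eqref{eq_marks}, and independently of the initial states, $Q$ is unmarked in the first $\lceil t\rceil$ $k$-steps with probability at least $1/2$.

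When both events occur, Proposition \ref{prop_renormalization}(i) shows that $Q$ is occupied at time $s=\lceil t\rceil N^k\ge t$, so it contains a $-$ at that time. By translation invariance, the origin is at $-$ at time $s$ with probability at least $(1-p)^{|Q|}/(2|Q|)$. For large $t$, this exceeds $\exp(-(\log t)^{C'+1})$.
\end{proof}

\begin{remark}
The same argument shows that a $k$-box filled with $-$ and surrounded by $+$ survives for a time $\frac14\exp(m^k)$ with probability at least $1/2$. This time is a stretched exponential of the side $bK^k$. The polynomial lifetime assumed in \cite{Blanquicett} therefore fails for some $\U$-Ising dynamics in every critical class.
\end{remark}

\subsection{Resistance 2: no fixation}

\begin{proof}[Proof of Theorem \ref{thm_counterexample}(ii)]
Here $r=2$ and $d\ge3$, so $m\ge2dK$. We first show that occupied $k$-boxes are much more frequent than marks of level $k$. We then use them to make a cube grow forever.

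A $0$-box is \emph{seeded} if it is initially entirely at $-$ and is unmarked in the $0$-step 0. A $(k+1)$-box is \emph{seeded} if both of the following hold:
\begin{itemize}
\item the sub-boxes lying on the $d$ edges through its first corner are seeded;
\item none of its sub-boxes is marked in the $k$-steps $1,\dots,N-1$.
\end{itemize}
A seeded $k$-box is occupied at $k$-time 1. This follows by induction on $k$, since these $d$ edges fill the box in $dK\le N-1$ sub-steps, as in the proof of Proposition \ref{prop_renormalization}.

Whether a $k$-box is seeded depends only on its initial states and on its clocks during the $k$-step 0. So different $k$-boxes are seeded independently, with a common probability $\pi_k$, and $\pi_0>0$. Moreover,
\[
\pi_{k+1}\ge\pi_k^{dK}(1-\varepsilon_k)^{K^dN}\ge\tfrac12\pi_k^{dK}.
\]
With $\lambda=1+\log(1/\pi_0)$, we deduce that $\pi_k\ge\exp(-\lambda(dK)^k)$. By contrast, \eqref{eq_marks} gives $\varepsilon_k\le\exp(-(2dK)^k)$.

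Set
\[
n_k=\lceil\exp(\lambda(dK)^k)\rceil\qquad\text{and}\qquad\tau_k=(dKn_k)^2.
\]
Let $\Gamma_k$ be the union of the $k$-boxes indexed by $\{0,\dots,n_k-1\}^d$. Then $\Gamma_{k+1}$ is the union of the $k$-boxes indexed by $\{0,\dots,Kn_{k+1}-1\}^d$. Let $\mathcal G_k$ be the event that both of the following hold:
\begin{itemize}
\item for all $1\le i\le d$ and $n_k\le j<Kn_{k+1}$, some seeded $k$-box has an index with $i$-th coordinate $j$ and all other coordinates in $\{0,\dots,n_k-1\}$;
\item no $k$-box in $\Gamma_{k+1}$ is marked in the first $N\tau_{k+1}$ $k$-steps.
\end{itemize}
Since $n_k^{d-1}\pi_k\ge n_k$, we have
\[
\PP_p(\mathcal G_k^c)\le dKn_{k+1}e^{-n_k}+(Kn_{k+1})^dN\tau_{k+1}\exp(-(2dK)^k).
\]
This is summable in $k$, because $n_{k+1}\le n_k^{dK}+1$ and $\log n_{k+1}=O((dK)^k)$.

\begin{claim}\label{claim_growth}
If $\mathcal G_k$ occurs and all $k$-boxes in $\Gamma_k$ are occupied at $k$-time $\tau_k$, then all $(k+1)$-boxes in $\Gamma_{k+1}$ are occupied at $(k+1)$-time $\tau_{k+1}$.
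\end{claim}

\begin{proof}
There are no marks of level $k$ in $\Gamma_{k+1}$ until $k$-time $N\tau_{k+1}$. During this period, occupied $k$-boxes of $\Gamma_{k+1}$ therefore remain occupied. In particular, the seeded ones are occupied from $k$-time 1 onwards.

We enlarge $\Gamma_k$ into $\Gamma_{k+1}$ by adding layers of $k$-boxes one at a time, first in direction $e_1$, then in direction $e_2$, and so on. Each new layer contains a seeded box. A box of this layer that is adjacent to an occupied box of the layer has a second occupied neighbor, along another axis, in the previous layer. By Proposition \ref{prop_renormalization}(ii), the layer is filled in at most $dKn_{k+1}$ $k$-steps.

There are at most $dKn_{k+1}$ layers. So all $k$-boxes in $\Gamma_{k+1}$ are occupied by $k$-time $\tau_k+\tau_{k+1}\le N\tau_{k+1}$. They are still occupied at $k$-time $N\tau_{k+1}$, which is $(k+1)$-time $\tau_{k+1}$.
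\end{proof}

Choose $k_0$ such that $\sum_{k\ge k_0}\PP_p(\mathcal G_k^c)\le1/2$. Let $\mathcal G$ be the event that all $k_0$-boxes in $\Gamma_{k_0}$ are seeded and that $\mathcal G_k$ occurs for all $k\ge k_0$. All the events involved are preserved when initial states are changed to $-$, when rings are added to the $-$ clocks, and when rings are removed from the $+$ clocks. By the Harris--FKG inequality (see \cite[Section 20.3]{LP} for Poisson processes), $\PP_p(\mathcal G)>0$.

On $\mathcal G$, the $k_0$-boxes in $\Gamma_{k_0}$ are occupied at $k_0$-time 1, and they remain so until $k_0$-time $\tau_{k_0}$. By Claim \ref{claim_growth}, for every $k\ge k_0$ the $k$-box containing the origin is occupied at $k$-time $\tau_k$. It is also unmarked in the $k$-step $\tau_k$. By Proposition \ref{prop_renormalization}(iii), the $0$-box containing the origin is occupied at arbitrarily large times. Hence one of its sites does not fixate at $+$.

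The event that some site does not fixate at $+$ thus has positive probability. It is invariant under translations, so by ergodicity it has probability 1.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M. Aizenman and J. L. Lebowitz. Metastability effects in bootstrap percolation. \emph{J. Phys. A} 21 (1988), 3801--3813.

\bibitem{BBMS1} P. Balister, B. Bollob\'as, R. Morris and P. Smith. Universality for monotone cellular automata. arXiv:2203.13806.

\bibitem{BBMS2} P. Balister, B. Bollob\'as, R. Morris and P. Smith. The critical length for growing a droplet. arXiv:2203.13808.

\bibitem{BBMS3} P. Balister, B. Bollob\'as, R. Morris and P. Smith. Subcritical monotone cellular automata. \emph{Random Structures Algorithms} 64 (2024), 38--61.

\bibitem{BBPS} P. Balister, B. Bollob\'as, M. Przykucki and P. Smith. Subcritical $\U$-bootstrap percolation models have non-trivial phase transitions. \emph{Trans. Amer. Math. Soc.} 368 (2016), 7385--7411.

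\bibitem{Blanquicett} D. Blanquicett. Fixation for two-dimensional $\U$-Ising and $\U$-voter dynamics. \emph{J. Stat. Phys.} 182 (2021). arXiv:2003.02420.

\bibitem{BDMS} B. Bollob\'as, H. Duminil-Copin, R. Morris and P. Smith. Universality for two-dimensional critical cellular automata. \emph{Proc. Lond. Math. Soc.} 126 (2023), 620--703.

\bibitem{BSU} B. Bollob\'as, P. Smith and A. Uzzell. Monotone cellular automata in a random environment. \emph{Combin. Probab. Comput.} 24 (2015), 687--722.

\bibitem{CC} R. Cerf and E. N. M. Cirillo. Finite size scaling in three-dimensional bootstrap percolation. \emph{Ann. Probab.} 27 (1999), 1837--1850.

\bibitem{CD} J. T. Cox and R. Durrett. Nonlinear voter models. In \emph{Random Walks, Brownian Motion, and Interacting Particle Systems}, Birkh\"auser, 1991, 189--201.

\bibitem{DEKNS} M. Damron, S. M. Eckner, H. Kogan, C. M. Newman and V. Sidoravicius. Coarsening dynamics on $\Z^d$ with frozen vertices. \emph{J. Stat. Phys.} 160 (2015), 60--72.

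\bibitem{Durrett} R. Durrett. Some peculiar properties of a particle system with sexual reproduction. In \emph{Stochastic Spatial Processes}, Lecture Notes in Math. 1212, Springer, 1986.

\bibitem{FSS} L. R. Fontes, R. H. Schonmann and V. Sidoravicius. Stretched exponential fixation in stochastic Ising models at zero temperature. \emph{Comm. Math. Phys.} 228 (2002), 495--518.

\bibitem{Gacs} P. G\'acs. Reliable computation with cellular automata. \emph{J. Comput. System Sci.} 32 (1986), 15--78.

\bibitem{GS} R. Gheissari and A. Sly. Rapid phase ordering of Ising dynamics on $\Z^2$. arXiv:2605.08052.

\bibitem{HS} I. Hartarsky and R. Szab\'o. Subcritical bootstrap percolation via Toom contours. \emph{Electron. Commun. Probab.} 27 (2022).

\bibitem{LP} G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.

\bibitem{Mareche} L. Mar\^ech\'e. Fixation for $\U$-Ising and $\U$-voter dynamics with frozen vertices. arXiv:2402.07807.

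\bibitem{Morris11} R. Morris. Zero-temperature Glauber dynamics on $\Z^d$. \emph{Probab. Theory Related Fields} 149 (2011), 417--434.

\bibitem{Morris17} R. Morris. Bootstrap percolation, and other automata. \emph{European J. Combin.} 66 (2017), 250--263.

\bibitem{Schonmann} R. H. Schonmann. On the behavior of some cellular automata related to bootstrap percolation. \emph{Ann. Probab.} 20 (1992), 174--193.

\bibitem{Swart} J. M. Swart. A course in interacting particle systems. arXiv:1703.10007.

\end{thebibliography}

\end{document}
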